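# The XY model in a layered random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** On $\mathbb Z^2$ we consider the scratched XY model. Horizontal edges have coupling $\beta$, and all vertical edges between rows $y$ and $y+1$ have coupling $\beta J_y$, where the $J_y\in(0,1]$ are i.i.d. and $\mathbb P(J_y\le t)=t^{\alpha+o(1)}$. We show that a phase with power-law correlations exists if and only if $\alpha>1$. Throughout this phase, the critical point included, the decay exponent is at most $1-1/\alpha$. For $1<\alpha<4/3$ this excludes the Kosterlitz–Thouless value $1/4$, so the model has the strong-disorder transition predicted in the physics literature.

**Contents**

1. Introduction
2. Construction of the hierarchy. Step 1: clusters
3. Construction of the hierarchy. Step 2: channels
4. Renormalized strips
5. Towards the inductive step. Sealing a seam
6. Conclusion of the proof of Theorem 4.4
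7. Extension to $\beta\ge\beta_c$

## 1. Introduction

In $\mathbb Z^2$, call *layer $y$* the set of vertical edges between rows $y$ and $y+1$. We sample i.i.d. numbers $J_y\in(0,1]$, the *environment*, with law $\mathbb P$. Given $\beta>0$, the edges of layer $y$ receive the coupling $\beta_e=\beta J_y$, and horizontal edges receive $\beta_e=\beta$. The XY model on a finite subgraph $\Lambda$ is the law of angles $\theta_v\in\mathbb T=\mathbb R/2\pi\mathbb Z$ with density proportional to
$$\exp\Big(\sum_{e=uv\in\Lambda}\beta_e\cos(\theta_u-\theta_v)\Big).$$
Its two-point function $G_\Lambda(u,v)=\langle\cos(\theta_u-\theta_v)\rangle$ increases with $\Lambda$, which defines it for infinite subgraphs as well. We write $G=G_{\mathbb Z^2}$, and
$$G^+(x)=G_{\mathbb Z\times\mathbb Z_+}\big((0,0),(x,0)\big)$$
for the correlation along the edge of a half-plane. Distances are measured in the supremum norm. We assume that, for some $0<\alpha<\infty$,
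$$\mathbb P(J_0\le t)=t^{\alpha+o(1)}\qquad(t\downarrow0).\tag{1.1}$$

Call $\beta$ *fast* if $\mathbb E\,G(0,v)$ decays faster than every power of $|v|$, and let $\beta_c$ be the supremum of the fast values. Arbitrarily weak layers run across the whole plane, so it is not clear whether $\beta_c$ is finite. If it is, one may ask whether the transition is still of Kosterlitz–Thouless type, with correlations decaying like $|v|^{-1/4+o(1)}$ at $\beta_c$. The following theorem addresses both questions.

**Theorem 1.1.** *Assume (1.1) and put $\zeta=1-1/\alpha$.*

*(a) If $\alpha\le1$, then $\beta_c=\infty$.*

*(b) If $\alpha>1$, then $1/(\pi\zeta)\le\beta_c<\infty$. Moreover, for every $\rho>0$ and all large $\beta$ there is a stationary sequence of a.s. positive random variables $A_y$ such that*
$$G(u,v)\ge A_{u_2}A_{v_2}(1+|u-v|)^{-\rho}\quad\text{for all }u,v\in\mathbb Z^2.\tag{1.2}$$

*(c) If $\alpha>1$, then for every $\beta\ge\beta_c$ and every $\delta>0$,*
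$$\lim_{n\to\infty}\mathbb P\Big(\frac1n\sum_{x=1}^nG^+(x)\ge n^{-\zeta-\delta}\Big)=1.\tag{1.3}$$

Since $G(0,(x,0))\ge G^+(x)$, the critical exponent cannot be $1/4$ when $1<\alpha<4/3$. Sections 2–6 prove (1.2), which gives $\beta_c<\infty$. The other assertions are proved in Section 7.

Three lines of earlier work lead to this theorem.

- **Disordered bosons.** With the horizontal direction read as imaginary time, the model is the classical counterpart of a chain of random Josephson junctions. Giamarchi and Schulz [GiS] raised the possibility that strong disorder changes the superfluid transition in one dimension. Altman, Kafri, Polkovnikov and Refael [AKPR] proposed that weak links do so, and the proposal has been much debated; see [YPPS]. Building on Kane and Fisher [KF], Pollet, Prokof'ev and Svistunov [PPS] predicted that at strong disorder the critical Luttinger parameter is $K=1/\zeta$. The classical model was studied numerically in [PYP]. In this theory $G^+(x)\approx x^{-1/K}$, so (1.3) is the inequality $K\ge1/\zeta$. We do not prove that equality holds at $\beta_c$, and we treat only the classical model.

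- **The planar XY model.** Without disorder, the power-law lower bound at low temperature is due to Fröhlich and Spencer [FS]; other proofs are in [AHPS, EL]. The exponent $1/4$ was predicted by Kosterlitz [Ko], and a proof is given in the preprint [O]. The closest rigorous results with disorder are those of Dario and Garban [DG] and Dario, van Engelenburg and Garban [DEG]. They obtain the power-law phase on supercritical percolation clusters and similar graphs. There a defect can be bypassed, whereas a layer has to be crossed. We know of no earlier rigorous result on either question under (1.1).

- **Percolation through random layers.** Layered disorder goes back to McCoy and Wu [MW]. Kesten, Sidoravicius and Vares [KSV] proved that oriented percolation survives rare bad layers. They group the layers into a hierarchy of clusters, give each cluster a mass, and estimate the masses by summing over genealogical trees. One attempt to cross a cluster has a cost exponential in its mass, but the isolation of the cluster leaves room for many attempts. Sections 2 and 3 are built on this idea. To reach the threshold $\alpha=1$ we credit the mass with almost the full logarithm of the number of attempts. The doubly exponential scales and the recursive tail estimate resemble those of Basu and Sly [BS].

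One difficulty has no counterpart in percolation. The good part of the environment has no long-range order, so we must show that its stiffness survives all scales. For this we convert the problem into one of statistical estimation, as Garban and Spencer [GSp] did in dimension three using [AMMSS] and [MMP]. Our estimator detects vortices through their logarithmic energy, as in [FS], and corrects isolated errors scale by scale, in the manner of Gács [Ga]. The use of two conditionally independent copies in Section 5 follows Garban and Sepúlveda [GSe].

## 2. Construction of the hierarchy. Step 1: clusters

Until the end of Section 6 we assume $\alpha>1$. Fix $0<\gamma\le1/100$ such that $s=1+20\gamma<\alpha$. Then $\mathbb EJ_0^{-s}<\infty$. Put $\epsilon=\gamma/2$. It suffices to prove (1.2) for $0<\rho\le\gamma^2/10^4$.

The construction involves two large numbers, $\beta_*\ge1$ and $L_0$, chosen in this order in Section 3. The value of $\beta\ge\beta_*$ is chosen last. Layer $y$ is *bad* if $\beta J_y<\beta_*$, and we identify it with the interval $[y,y+1]$. Set
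$$L_{j+1}=L_j^{1+\gamma},\qquad M_j=L_{j+1}/200 .$$

For each $j\ge0$ we construct a family of intervals with integer endpoints and disjoint interiors, the *clusters of level $j$*. Each has a real *mass* $m$. Some of them are set aside as *seams of level $j$*. A row is *$j$-free* if, for each $i<j$, its distance from every seam of level $i$ is at least $L_i^{1+\epsilon}$. The construction will guarantee that
$$\text{each bad layer lies in a cluster of level } j\text{ or in a seam of lower level},\tag{2.1}$$
and that every cluster $[a,b]$ of level $j$ satisfies
$$a,b\text{ are }j\text{-free},\qquad m\ge-\gamma\log L_j,\qquad b-a\le L_j(1+m^+).\tag{2.2}$$

**Level 0.** The clusters are the bad layers. Layer $y$ has mass $\log(1/J_y)$.

**Level $j+1$.** Divide the clusters of level $j$ into maximal *runs*, in which consecutive clusters are at distance less than $10M_j$. There are three cases.

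1. If a run consists of one cluster, of mass $m\le0$, that cluster is declared a seam of level $j$. It produces no cluster of level $j+1$.

2. If a run consists of one cluster, of mass $m>0$, move each endpoint outwards to the first $(j+1)$-free row at distance between $M_j$ and $2M_j$. The resulting cluster of level $j+1$ has mass
$$m'=m-(\gamma-\rho)\log L_j.\tag{2.3}$$
The two added intervals are its *pads*.

3. If a run consists of $n\ge2$ clusters, the smallest interval containing them is a cluster of level $j+1$, with mass
$$m'=\sum_{i=1}^n(m_i+2\gamma\log L_j).\tag{2.4}$$

The rows required in case 2 exist. Seams of level $i\le j$ have length at most $L_i$ and are at least $10M_i$ apart. They therefore exclude a fraction $O(L_i^{-\gamma/2})$ of any interval of length $M_j$. For large $L_0$ this shows that
$$\text{every interval of length at least } M_j\text{ contains a }(j+1)\text{-free row}.\tag{2.5}$$

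Property (2.1) and the first two parts of (2.2) follow directly from the rules. In case 2 the new length is at most $L_j(1+(m')^++\gamma\log L_j)+4M_j$. In case 3 it is at most $L_{j+1}\sum_i(1+m_i^+)\le L_{j+1}m'$. Thus the last part of (2.2) also holds for large $L_0$.

A row is *regular* if, for every $j$, its distance from all clusters of level $j$ exceeds $L_{j+1}$. A regular row is $j$-free for every $j$.

**Lemma 2.1.** *If $L_0$ is large, and then $\beta$ is large, all runs are a.s. finite, and row $0$ is regular with probability at least $3/4$.*

*Proof.* We record the ancestry of a cluster by a *skeleton*. A skeleton of level 0 is a bad layer. A skeleton of level $j+1$ is a sequence of $n\ge1$ skeletons of level $j$, in which the lowest layer of each lies between $1$ and $L_{j+1}$ layers above the highest layer of its predecessor. Its mass is given by (2.3) if $n=1$ and by (2.4) otherwise. Each cluster has a skeleton of the same level and mass, because the extreme layers of the skeleton stay within $L_j$ of the endpoints of the cluster.

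Let $\mathcal Z_j$ be the expected sum of $e^{sm}$ over skeletons of level $j$ with lowest layer $0$. Distinct layers are independent, so
$$\mathcal Z_{j+1}\le L_j^{-s(\gamma-\rho)}\mathcal Z_j+\sum_{n\ge2}L_{j+1}^{n-1}\big(L_j^{2\gamma s}\mathcal Z_j\big)^n.\tag{2.6}$$
We claim that $\mathcal Z_j\le L_j^{-1-10\gamma}$. For $j=0$ this holds for large $\beta$, since $\mathcal Z_0=\mathbb E[J_0^{-s};\beta J_0<\beta_*]\to0$.

Assume the claim for $j$. Since $s(\gamma-\rho)\ge\gamma+19\gamma^2$, the first term of (2.6) is at most $\frac12L_{j+1}^{-1-10\gamma}$. Since $s\le1.2$, the series has ratio at most $L_j^{-6\gamma}$ and first term at most $L_j^{-1-14\gamma}$. Its sum is therefore also at most $\frac12L_{j+1}^{-1-10\gamma}$, which proves the claim.

The $n$-th term of the series bounds the probability that the skeletons of $n$ consecutive clusters of a run begin at a given layer. The same holds for ending at a given layer. Hence runs are finite.

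Finally, (2.2) gives $1+m^+\le L_j^{\gamma s}e^{sm}$ for a cluster of level $j$. The probability that such a cluster comes within $L_{j+1}$ of row $0$ is thus at most
$$CL_{j+1}L_j^{\gamma s}\mathcal Z_j\le CL_j^{-7\gamma}.$$
The sum over $j$ is less than $1/4$ for large $L_0$. ∎

**Definition 2.2.** An interval $[a,b]$ is *sparse* if its bad layers are covered by disjoint subintervals, again called seams, with the following properties. Each seam is assigned a *size* $L$, which is at least its length. A seam of size $L$ is at distance at least $L^{1+\epsilon}$ from $a$, from $b$, and from every other seam of size at least $L$.

By (2.2), two seams of our construction are either nested or disjoint. Keep the maximal seams of level less than $j$, and give size $L_i$ to those of level $i$. Then (2.1) and (2.2) show that
$$[a,b]\text{ is sparse if } a,b\text{ are }j\text{-free and }(a,b)\text{ meets no cluster of level }j.\tag{2.7}$$

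## 3. Construction of the hierarchy. Step 2: channels

We now show that the mass of a cluster bounds the cost of crossing it.

We use Ginibre's inequalities [Gin]. For nonnegative couplings and integers $k_v$, the expectation $\langle\cos\sum_vk_v\theta_v\rangle$ is nonnegative and increases with each coupling, and any two such cosines are nonnegatively correlated. Fixing $\theta_w=0$, and using also $\langle\sin\theta_u\sin\theta_v\rangle\ge0$, one gets the standard consequence
$$G_\Lambda(u,v)\ge G_\Lambda(u,w)\,G_\Lambda(w,v).\tag{3.1}$$
By monotonicity we may, and do, lower all couplings outside bad layers to $\beta_*$.

**Notation.** The *slab* $[a,b]$ is the subgraph on $\mathbb Z\times[a,b]$ with the horizontal edges of rows $a$ and $b$ removed. The vertices of these two rows are its *leaves*. Its *channel of width $L$* is obtained by keeping the columns $|x|\le L$ and erasing all leaves except the *terminals* $(0,a)$ and $(0,b)$. The *strength* $T_L[a,b]$ is the two-point function between the terminals in the channel. Erasing a leaf does not change correlations among the other vertices.

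**Theorem 3.1.** *There are $\beta_*,L_*<\infty$ and $c_*>0$, depending only on $\epsilon$ and $\rho$, with the following property. Let $[a,b]$ be sparse, with $H=b-a\ge2$. Suppose that each of its seams has size $L\ge L_*$ and strength $T_L\ge L^{-\rho}$. Let $\Lambda$ be the part of the slab in columns $-10H,\dots,10H$. Then*
$$G_\Lambda\big((0,a),(x,b)\big)\ge c_*H^{-\rho/3}\qquad\text{for }|x|\le H.$$

We first deduce (1.2) from this theorem, whose proof occupies Sections 4–6. The theorem fixes $\beta_*$, and we take $L_0\ge L_*$ large in terms of all the constants so far. The next lemma says that weak channels in parallel add up linearly.

**Lemma 3.2.** *Let $\Lambda,\Lambda'$ be finite parts of two disjoint slabs, and let $o\in\Lambda$, $o'\in\Lambda'$. Let $u_1,\dots,u_n$ be distinct top leaves of $\Lambda$ and $u_1',\dots,u_n'$ distinct bottom leaves of $\Lambda'$, with $G_\Lambda(o,u_i)\ge g$ and $G_{\Lambda'}(o',u_i')\ge g$. Join each $u_i$ to $u_i'$ by a separate copy of a channel of strength $T$. In the resulting graph, the two-point function between $o$ and $o'$ is at least $c(\beta_*)\,g^2\min(1,nT)$.*

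*Proof.* Discarding channels, we may assume $n\le\lceil1/T\rceil$. Let $w$ be the density, relative to the uniform law, of the angle between the terminals of an isolated channel. Then $\hat w\ge0$ and $\hat w(1)=T$.

Given all the $\sin\theta_v$, the signs of the $\cos\theta_v$ form a ferromagnetic Ising model. So the signs at the two terminals agree with conditional probability at least $1/2$. This says that $w(\theta'-\theta)\ge w(\pi-\theta'-\theta)$ for $|\theta|,|\theta'|<\pi/2$, that is, $w$ is nonincreasing on $[0,\pi]$. Thus $w$ is a mixture of uniform laws on intervals $[-r,r]$ with $r\le\pi$. Since $|\sin kr|\le k\sin r$, we get $\hat w(k)\le T$ for $k\ge1$.

Let $\langle\cdot\rangle$ denote the product of the XY measures on $\Lambda$ and $\Lambda'$. The two-point function equals
$$\frac{\big\langle e^{i(\theta_{o'}-\theta_o)}\prod_iw(\theta_{u_i}-\theta_{u_i'})\big\rangle}{\big\langle\prod_iw(\theta_{u_i}-\theta_{u_i'})\big\rangle}.$$
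Expand each $w$ in the numerator in a Fourier series. All terms are nonnegative, and those with a single nonzero frequency, equal to $1$, contribute at least $ng^2T$.

In the denominator, integrate first over the angles $\theta_{u_i}$. This convolves $w$ with the density of a single edge, whose Fourier coefficients are nonnegative and sum to at most $e^{\beta_*}$. The denominator is therefore at most $(1+e^{\beta_*}T)^n\le\exp(2e^{\beta_*})$. ∎

**Lemma 3.3.** *A cluster $[a,b]$ of level $j$ and mass $m$ has $T_{L_j}[a,b]\ge L_j^{-\rho}e^{-m^+}$.*

*Proof.* A single edge with coupling at least $J\le1$ has strength at least $J/3$. This settles level 0.

Assume the lemma up to level $j$. A seam of level $i\le j$ then has strength at least $L_i^{-\rho}$. By (2.7), Theorem 3.1 applies to the pads and to the gaps within a run. Gaps of length at most 1 need no estimate beyond that for a single edge.

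In case 3, join the channels of the $n$ clusters and of the gaps in series. Strengths multiply, and each gap contributes at least $L_j^{-\rho}$. The new strength is at least
$$\prod_iL_j^{-2\rho}e^{-m_i^+}\ge e^{-m'},$$
by (2.2) and (2.4).

In case 2, there are at least $L_j^\gamma/800$ disjoint translates of the old channel with terminals in columns $|x|\le M_j$. Apply Lemma 3.2 to the two pads, with $g=c_*L_{j+1}^{-\rho/3}$. The new strength is at least
$$c\,L_{j+1}^{-2\rho/3}\min\big(1,L_j^{\gamma-\rho}e^{-m}\big)\ge L_{j+1}^{-\rho}e^{-(m')^+}.$$
In both cases only columns $|x|\le L_{j+1}$ were used. ∎

*Proof of (1.2).* Let $u,v$ lie in regular rows $y\le y'$, with $n=|u-v|\ge1$. Let $j$ be minimal with $M_j\ge n$. By (2.5) there is a $j$-free row $y''\in[y'+2n,y'+3n]$. Since $y'$ is regular, $[y,y'']$ meets no cluster of level $j$. By (2.7) and Lemma 3.3, Theorem 3.1 applies to $[y,y'']$ and to $[y',y'']$. Taking $w=(u_1,y'')$ in (3.1) gives $G(u,v)\ge c_*^2(4n)^{-2\rho/3}$.

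By Lemma 2.1 and ergodicity, regular rows exist a.s. For arbitrary $u$ and $v$, move vertically to the nearest regular rows and use (3.1) again. This gives (1.2). Two given rows are both regular with probability at least $1/2$, so $\beta$ is not fast. ∎

## 4. Renormalized strips

In Sections 4–6 we fix a slab as in Theorem 3.1, and we write $C,c$ for absolute positive constants. Parameters are chosen in the following order: a small $\eta\le\rho/12$, a small $\sigma$, a large power of two $N_0$, and finally $\beta_*$ and $L_*$.

Let $N_{k+1}$ be the least power of two that is at least $N_k^{1+\epsilon/10}$, and put
$$Q_k=N_k^{40},\qquad R_k=Q_k^{10},\qquad\ell_0=1,\qquad\ell_{k+1}=R_k\ell_k,\qquad\sigma_k=\frac\sigma2+\sum_{i<k}\frac1{N_i}\le\sigma.$$
Then $\ell_k\le N_k^{4000/\epsilon}$, so $\ell_k^\rho\le N_k$. Also $\log\ell_{k+1}/\log\ell_k\to1+\epsilon/10$.

The *rank* of a seam of size $L$ is the least $k$ with $\ell_k\ge3L$. Since $(1+\epsilon/10)^3<1+\epsilon$, we can take $L_*>R_0N_0+1$ so large that
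$$L^{1+\epsilon}\ge4\ell_{k+2}\quad\text{for a seam of size $L$ and rank }k.\tag{4.1}$$
The slabs left when the seams of rank at least $k$ are removed are called *$k$-strips*.

**The estimation problem.** Keep all edges of the 0-strips. In a seam of size $L$ and rank $k$, keep only the translates of its channel of width $L$ by multiples of $\ell_k$. The retained edges and channels are called *links*.

Give the endpoints of the links independent uniform angles $\vartheta_v$. For each link $e$, from $u$ to $v$, independently sample $\omega_e$ with the law of $\theta_v-\theta_u$ in the XY model on that link alone. The *observations* are
$$W_e=\vartheta_v-\vartheta_u+\omega_e\in\mathbb T.$$
We write $\mathbf P,\mathbf E$ for this experiment. A random variable is *observed* if it is a function of the $W_e$. For a channel in a seam of rank $k$ we have $\mathbf Ee^{i\omega_e}\ge L^{-\rho}\ge1/N_k$.

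**Lemma 4.1.** *If an angle $U$ is a function of the observations on links contained in a finite graph $\Lambda$, then $G_\Lambda(u,v)\ge|\mathbf Ee^{i(\vartheta_v-\vartheta_u-U)}|$.*

*Proof.* By Bayes' formula, the law of $\vartheta$ given these observations is a marginal of the XY model on these links, with some terms $\cos(\theta_z-\theta_{z'})$ replaced by $\cos(\theta_z-\theta_{z'}-\psi_{zz'})$. The inequality of Messager, Miracle-Solé and Pfister [MMP] (see also the appendix of [GSp]) states that, for any phases $\psi$, the modulus of $\langle e^{i(\theta_v-\theta_u)}\rangle$ is at most its value for $\psi=0$. ∎

**Notation.** Let $\mathsf S_h$ be the slab $[0,h+1]$; we call $h$ its *height*. Edges point upwards or to the right. A *plaquette* is a unit square with four edges. For a function $\xi$ on edges, $\xi(\pi)$ is its signed sum along a path $\pi$, and $d\xi(p)$ is its sum counterclockwise around a plaquette $p$. For finitely supported $f$, regarded as a flow, $f\cdot\xi=\sum_ef(e)\xi_e$. We use the same dot for functions of plaquettes or of integers. Edges and plaquettes are located at their centres. A family of variables is *$r$-dependent* if subfamilies located more than $r$ apart are independent.

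An *array* on $\mathsf S_h$ consists of random variables $\theta_v\in\mathbb T$ and $\xi_e\in\mathbb R$, together with observed variables $Y_e\in\mathbb T$ and $\Gamma_p\in\mathbb R$, such that
$$Y_{uv}\equiv\theta_v-\theta_u+\xi_{uv},\qquad\Gamma_p\equiv d\xi(p)\pmod{2\pi}.\tag{4.2}$$
The *charge* of $p$ is the integer $q_p=(\Gamma_p-d\xi(p))/2\pi$. Thus $\Gamma_p$ is the observer's guess for the real number $d\xi(p)$, and a charge is a wrong guess. To *centre* an array is to subtract $\mathbf E\xi$ from $\xi$ and $Y$, and $d\mathbf E\xi$ from $\Gamma$. This does not change the charges.

A flow without sources, supported in a rectangle, is a linear combination of the boundaries $\partial p$ of plaquettes of that rectangle. If $f$ is a unit flow from $u$ to $v$ in a rectangle, we may therefore write $f=\pi+\sum_p\psi(p)\partial p$ with $\pi$ a path. The observed angle $Y[f]=Y(\pi)+\psi\cdot\Gamma$ then satisfies
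$$Y[f]\equiv\theta_v-\theta_u+f\cdot\xi\quad\text{if the rectangle contains no charge}.\tag{4.3}$$

**Definition 4.2.** A *$k$-system* of height $h$ for a $k$-strip $S$ is an array on $\mathsf S_h$ with the following additional data. Each bottom (top) leaf $o$ of $S$, with abscissa $x$, is assigned to the bottom (top) leaf $v(o)$ of $\mathsf S_h$ with abscissa $\lfloor x/\ell_k\rfloor$. Located at $v(o)$ are an observed angle $Z_o$ and real random variables $\tau_o,\kappa_o$. We require:

$(a_k)$ All variables are functions of the $\vartheta$ and $\omega$ in $S$, and they are 10-dependent. The observed ones at abscissa $x$ use only links within horizontal distance $10\ell_k$ of $\ell_kx$.

$(b_k)$ $\mathbf E\xi_e=0$, $\;|\xi_e|,|\Gamma_p|\le N_k$, and $\operatorname{Var}(f\cdot\xi)\le\sigma_k^2\|f\|_2^2$ for all $f$.

$(c_k)$ $\mathbf P(q_p\ne0)\le Q_k^{-200}$.

$(d_k)$ $Z_o\equiv\theta_{v(o)}-\vartheta_o+\tau_o+\kappa_o$. The family $(\tau_o)$ is independent of the family $(\xi_e)$, and
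$$|\mathbf Ee^{i\tau_o}|\ge\ell_k^{-2\eta},\qquad\mathbf E|\kappa_o|\le N_k^{-5}.$$

Property $(b_k)$ says that the stiffness is preserved, while $(d_k)$ ties the renormalized angles to the original ones. Note that $\ell_k^{-2\eta}\ge1/N_k$, and that systems of different $k$-strips are independent.

We need two estimates on the noise $\xi$. They apply equally to several $k$-systems stacked on top of one another. For the first, divide the edges into boundedly many classes of independent variables. Bernstein's inequality then gives
$$\mathbf P(|f\cdot\xi|>t)\le C\exp\Big(-c\min\Big\{\frac{t^2}{\sigma^2\|f\|_2^2},\frac t{N_k\|f\|_\infty}\Big\}\Big).\tag{4.4}$$

For the second, let $V$ consist of one or two points. Call $f$ a *fan of radius $n$ about $V$* if $|f(e)|\le C_1/(1+\operatorname{dist}(e,V))$ and $f$ vanishes beyond distance $C_1n$ from $V$. Here $C_1$ is a large absolute constant.

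The basic example is as follows. Take a leaf $v$ and a horizontal segment of $n$ vertices, at vertical distance between $n/3$ and $3n$ from $v$ and horizontal distance at most $10n$. Average the $n$ lattice paths that follow the straight lines from $v$ to the vertices of the segment. An edge at distance $r$ from $v$ is used by $O(n/(1+r))$ of them. So this flow, which we call a *cone*, is a fan.

**Lemma 4.3.** *If $\sigma$ is small in terms of $\eta$, every fan $f$ of radius $n$ satisfies*
$$|\mathbf Ee^{if\cdot\xi}|\ge(Cn)^{-\eta}.\tag{4.5}$$
*Let $f,f'$ be fans of radius $n$ about two points at distance $r\in[100,n]$, each vanishing within distance $r/4$ of the other's point. Then*
$$|\mathbf Ee^{i(f-f')\cdot\xi}|\le(Cn/r)^{3\eta}\,|\mathbf Ee^{if\cdot\xi}|\,|\mathbf Ee^{if'\cdot\xi}|.\tag{4.6}$$

*Proof.* Let $X_m$ be the part of $f\cdot\xi$ coming from edges at distance less than $2^m$ from $V$, and let $a_m(f)=|\mathbf Ee^{iX_m}|$. Split $X_{m+1}-X_m$ into the part at distance less than $2^m+11$ and the rest. The first part has $L^2$ norm at most $C\sigma2^{-m/2}$. The second has $L^2$ norm at most $C\sigma$ and is independent of $X_m$. Therefore
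$$|a_{m+1}-a_m|\le C\sigma(a_m+2^{-m/2}),\qquad a_0\ge1-C\sigma.$$
For small $\sigma$, induction gives $a_m\ge2^{-\eta(m+1)}$ and $2^{-\eta}\le a_{m+1}/a_m\le2^\eta$. This proves (4.5).

The same bounds hold for $f-f'$, with $V$ the pair of points. If $r/8<2^m\le r/4$, independence gives $a_m(f-f')=a_m(f)a_m(f')$. Applying the ratio bounds to these three quantities up to scale $Cn$ proves (4.6). ∎

We can now state the inductive step.

**Theorem 4.4.** *Let $S$ be a $(k+1)$-strip. Suppose that each $k$-strip in $S$ has a $k$-system of height at least $R_kN_k$, and let $h$ be the sum of these heights. Then $S$ has a $(k+1)$-system of height $\lfloor h/R_k\rfloor-2$.*

Its proof is deferred to the next two sections.

*Proof of Theorem 3.1.* If $H\le R_0N_0+1$ there are no seams, and a single path gives the bound with a suitable $c_*$. Assume that $H$ is larger.

On a 0-strip take $\theta=\vartheta$, $\xi=\omega\in(-\pi,\pi)$, $Y=W$ and $Z=\tau=\kappa=0$. Let $\Gamma_p$ be the representative of $dY(p)$ in $(-\pi,\pi]$. For large $\beta_*$ this is a 0-system.

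We next keep track of heights. Let $S$ be a $k$-strip of thickness $H_S$. It contains at most $2^{-m(1+\epsilon)}H_S$ seams with size in $[2^m,2^{m+1})$. For large $L_*$, the heights of the 0-systems in $S$ therefore sum to at least $H_S/2$. At step $i$, Theorem 4.4 divides the total height by $R_i$ and loses at most a further factor $1-3/N_i$. So, as long as the construction proceeds, the height $h$ of the $k$-system for $S$ satisfies
$$H_S/4\le\ell_kh\le H_S.$$

While some seam has rank at least $k$, (4.1) shows that all these heights are at least $R_kR_{k+1}$, so Theorem 4.4 applies. After that the slab is a single strip, and we continue as long as its height permits. We stop at some $k\ge1$, with one system of height $100\le h<R_kN_k$.

Let $o=(0,a)$ and $o'=(x,b)$. The leaves $v(o)$ and $v(o')$ are at horizontal distance at most $4h+1$. Take the cones from these leaves to a common segment of $h$ vertices at mid-height, starting in column 0. Their difference $f$ is a unit flow from $v(o)$ to $v(o')$, and it is a fan of radius $h$. Put $U=Z_o+Y[f]-Z_{o'}$. By $(a_k)$, this angle uses only links in $\Lambda$. By (4.3) and $(c_k)$, outside an event of probability $Ch^2Q_k^{-200}$,
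$$U\equiv\vartheta_{o'}-\vartheta_o+f\cdot\xi+\tau_o-\tau_{o'}+\kappa_o-\kappa_{o'}.$$
The variables $f\cdot\xi$, $\tau_o$ and $\tau_{o'}$ are independent. Lemma 4.1, (4.5) and $(d_k)$ give
$$G_\Lambda(o,o')\ge\ell_k^{-4\eta}(Ch)^{-\eta}-3N_k^{-5}.$$
The first term is at least $N_k^{-3}$, so the right side is at least $cH^{-4\eta}\ge cH^{-\rho/3}$. ∎

## 5. Towards the inductive step. Sealing a seam

We now drop the index $k$ from $N,Q,R,\ell$. The purpose of this section is to join the $k$-systems in $S$ into a single array. The noise on the new edges may be as large as a power of $N$, but charges must stay rare.

Fix a seam of rank $k$. Let $v_x^-$ and $v_x^+$ be the leaves that face it from below and from above, and regard both as located at $(x,0)$. Put $D_x=\theta_{v_x^+}-\theta_{v_x^-}$. Let $o^\pm$ be the terminals of the channel $e$ at abscissa $\ell x$. By $(d_k)$, the observed angle $\widetilde W_x=W_e+Z_{o^+}-Z_{o^-}$ satisfies
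$$\widetilde W_x\equiv D_x+\tilde\omega_x+\tilde\kappa_x,\qquad\tilde\omega_x=\omega_e+\tau_{o^+}-\tau_{o^-},\qquad\tilde\kappa_x=\kappa_{o^+}-\kappa_{o^-}.$$
The $\tilde\omega_x$ are 10-dependent and jointly independent of $\xi$. Moreover
$$|\mathbf Ee^{i\tilde\omega_x}|\ge N^{-3},\qquad\mathbf E|\tilde\kappa_x|\le2N^{-5}.\tag{5.1}$$

Let $\pi_x^\pm$ be the path of three edges from $v_x^\pm$ to $v_{x+1}^\pm$, and put $\nu_x=\xi(\pi_x^+)-\xi(\pi_x^-)$. Let $u$ be a real sequence with $u_{x+1}-u_x=-\nu_x$. Write $\bar u_I$ for its average over an interval $I$.

Let $K_0$ be a large absolute power of two, and let $K_{i+1}$ be the least power of two that is at least $K_i^{3/2}$. Put $n_0=N^9$ and $n_{i+1}=K_i^7n_i$. Let $i_*$ be the first index with $K_{i_*}\ge N$, and put $n_*=n_{i_*}$. Then $n_*\le N^9K_{i_*}^{14}\le N^{37}$. Finally, put
$$B_x=\bar u_{[x,x+n_*)}-u_x.$$
This does not depend on the choice of $u$.

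**Lemma 5.1.** *For each $x$ there is an angle $U_x$, a function of the variables $Y,\Gamma,\widetilde W$ within distance $10n_*$ of $(x,0)$, that is within $1/2$ of $D_x+B_x$ in $\mathbb T$ with probability at least $1-Q^{-198}$.*

*Proof.* Take $x=0$, and normalize $u$ by $u_0\equiv D_0$ with $u_0\in[0,2\pi)$. All variables below are located within distance $10n_*$ of the origin. Call a quantity *known* if it is a function of $Y$, $\widetilde W$ and the real numbers $d\xi(p)$ in this region. It suffices to find a known angle that is within $1/2$ of $\bar u_{[0,n_*)}$ with probability at least $1-2Q^{-200}$. Indeed, substituting $\Gamma$ for $d\xi$ changes that angle with probability at most $Cn_*^2Q^{-200}$.

By (4.2), the increments of $D_x-u_x$ equal $Y(\pi_x^+)-Y(\pi_x^-)$ modulo $2\pi$. Hence
$$u_x+\tilde\omega_x+\tilde\kappa_x\ \text{ is known modulo }2\pi.\tag{5.2}$$
Let $\varphi$ be a function on $\mathbb Z$ with sum zero and partial sums $\Phi(x)=\sum_{x'\le x}\varphi(x')$. A *flow for $\varphi$* is a flow with source $\pm\varphi(x)$ at $v_x^\pm$ and no other sources. Summation by parts gives $\varphi\cdot u=\sum_x\Phi(x)\nu_x$, and $\sum_x\Phi(x)(\pi_x^+-\pi_x^-)$ is a flow for $\varphi$. Two flows for $\varphi$ differ by a combination of plaquette boundaries. Therefore
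$$\varphi\cdot u-f\cdot\xi\ \text{ is known, for every flow } f\text{ for }\varphi.\tag{5.3}$$

An *$i$-window* is an interval of $n_i$ integers. For $i\le i_*$ we define *good* $i$-windows so that the following hold.

(i) Whether an $i$-window is good depends only on variables within distance $5n_i$ of it. It is bad with probability at most $K_i^{-8000}$.

(ii) Suppose that two realizations agree on all known quantities, and that an $i$-window $I$ is good in both. Then $\bar u_I-\bar u_I'$ is within $\delta_i=\frac14+\sum_{j<i}50/K_j\le\frac12$ of $2\pi\mathbb Z$.

These properties prove the lemma. Take two realizations that are conditionally independent given the known quantities. With probability at least $1-2Q^{-200}$, the window $[0,n_*)$ is good in both. The second realization can be written as a function of the known quantities and an independent uniform variable. Fixing a suitable value of that variable, we obtain the required angle $\bar u'_{[0,n_*)}$.

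**Step 0.** Let $I$ be a 0-window. For $x\in I$, let $f_x$ be the cone from $v_x^+$ to $I\times\{n_0\}$, minus its mirror image below the seam. Let $\bar f$ be the uniform vertical unit flow from $I\times\{0\}$ to the same segment, again minus its mirror image. Set
$$\mu_x=\mathbf Ee^{i(f_x\cdot\xi+\tilde\omega_x)},\qquad\Sigma_I=e^{-i\bar f\cdot\xi}\,\frac1{n_0}\sum_{x\in I}\mu_x^{-1}e^{i(f_x\cdot\xi+\tilde\omega_x+\tilde\kappa_x)}.$$
Apply (5.3) to $f_x-\bar f$, and then use (5.2). This shows that $e^{i\bar u_I}\Sigma_I$ is known. Call $I$ good if $|\Sigma_I-1|\le1/10$. Then (ii) holds.

By (4.5) and (5.1), $|\mu_x|\ge N^{-4}$. Removing the $\tilde\kappa_x$ therefore changes $\Sigma_I$ by at most $2/N$ in $L^1$. Also $\mathbf E|\bar f\cdot\xi|\le C\sigma$. The remaining average has mean 1. By (4.6), its second absolute moment is at most
$$\frac{200N^8}{n_0}+\frac1{n_0^2}\sum_{x\ne x'\in I}\Big(\frac{Cn_0}{|x-x'|}\Big)^{3\eta}\le1+C\eta+\frac{200}N.$$
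Thus (i) holds if $\eta$ and $\sigma$ are small and $N_0$ is large.

**Step $i+1$.** Write $K=K_i$ and $n=n_i$, and let $I=[z,z+K^7n)$. For $|t|\le3K^8$, let $I_t$ be the $i$-window starting at $z+tn/K$, and let $\lambda_t$ be the uniform probability measure on it. For $|t|\le2K^8$ we use the following *tests*:

- the sliding test $\varphi=\lambda_{t+1}-\lambda_t$;
- for $r\in\{K^2,K^4\}$, the logarithmic test
$$\varphi=\frac1{\log_2K}\sum_m\varphi_m,\qquad\varphi_m=\frac1m\sum_{m\le l<2m}(\lambda_{t+l}-\lambda_{t-l}),$$
where $m$ runs over the powers of two in $[r,rK)$.

If $\varphi$ is supported in an interval of length $w$, a flow for it is built as follows. Above the seam, the edge from $(x,y)$ to $(x,y+1)$ carries $\varphi(x)(1-y/w)^+$. For $1\le y\le w$, the edge from $(x,y)$ to $(x+1,y)$ carries $\Phi(x)/w$. Below the seam we take minus the mirror image.

For a sliding test this gives $\|f\|_2^2\le C/K$. For $\varphi_m$, put $w=mn/K$. We obtain a flow bounded by $C/w$ and supported within distance $Cw$ of $I_t$. Summing over $m$, we get $\|f\|_2^2\le C/\log K$ for a logarithmic test. In all cases $\|f\|_\infty\le C/n$.

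Call $I$ good if $|f\cdot\xi|\le1/2$ for all tests, and there are no two bad windows $I_t,I_{t'}$ with $|t-t'|>12K$. Two such windows are independent. By (4.4), $I$ is bad with probability at most
$$CK^{16}K^{-16000}+CK^8\big(K^{-c/\sigma^2}+e^{-cN}\big)\le K_{i+1}^{-8000}.$$
Here we used $K_0\le K<N$. This proves (i).

For (ii), put $\Delta_t=\bar u_{I_t}-\bar u'_{I_t}$. By (5.3), $|\varphi\cdot(u-u')|\le1$ for every test. In particular $|\Delta_{t+1}-\Delta_t|\le1$. There are $t_1,t_2$ such that $I_t$ is good in both realizations whenever $t$ is more than $12K$ away from $t_1$ and $t_2$. For such $t$, $\Delta_t$ is within $\delta_i$ of $2\pi j_t$ for an integer $j_t$, and $j_t$ is constant on intervals of such $t$.

We define exceptional zones in two cases.

- If $|t_1-t_2|>2K^3$, there are two zones, of radius $12K$ about $t_1$ and $t_2$, and we take $r=K^2$.
- Otherwise there is one zone, of radius $3K^3$ about $t_1$, and we take $r=K^4$.

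Suppose a zone meets $[0,K^8]$, and let $j_-$ and $j_+$ be the integers on its two sides. The logarithmic test at its centre gives $2\pi|j_+-j_-|\le1+2\delta_i$. Hence $j_+=j_-$.

So there is a single integer $j$ with $|\Delta_t-2\pi j|\le\delta_i$ for all but at most $7K^3$ values of $t\in[0,K^8]$. For the exceptional values the sliding tests give $|\Delta_t-2\pi j|\le\delta_i+7K^3$. Finally, $\bar u_I-\bar u_I'$ is the average of the $K^7$ numbers $\Delta_0,\Delta_K,\dots,\Delta_{K^8-K}$. It is therefore within $\delta_i+49/K$ of $2\pi j$. ∎

**The sealed array.** Write $U_x\equiv D_x+B_x+r_x$ with $r_x\in(-\pi,\pi]$. Insert an edge from $v_x^-$ to $v_x^+$, with $Y=U_x$ and $\xi=B_x+r_x$. Merge it with the two adjacent leaf edges into one *seam edge*, adding the values of $Y$ and of $\xi$. On each new plaquette $p$, let $\Gamma_p$ be the representative of $dY(p)$ in $(-\pi,\pi]$. For the plaquette between columns $x$ and $x+1$,
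$$d\xi(p)=(B_{x+1}+r_{x+1})-(B_x+r_x)-\nu_x=r_{x+1}-r_x-\frac1{n_*}\sum_{x\le x'<x+n_*}\nu_{x'}.$$
By Lemma 5.1 and (4.4), this has modulus at most $2$ with probability at least $1-Q^{-197}$. In that case $p$ has no charge.

Do this at every seam of rank $k$ in $S$, and centre the result. We obtain a $Q$-dependent array on $\mathsf S_h$ with
$$|\xi_e|,\ |\Gamma_p|,\ |q_p|\le Q,\qquad\mathbf P(q_p\ne0)\le Q^{-197}.\tag{5.4}$$

Write $\xi=\xi^\circ+\xi^*$, where $\xi^*$ is the part on the seam edges. The old noise $\xi^\circ$ still satisfies the variance bound in $(b_k)$, and (4.4). Rows of seam edges are at least $RN$ apart, and equally far from the top and bottom. Suppose that $f$ meets at most one of these rows, and let $\|f\|_*$ be its $\ell^2$ norm there. Hoeffding's and Hölder's inequalities give
$$\mathbf P(|f\cdot\xi^*|>t)\le2\exp\Big(-\frac{ct^2}{Q^3\|f\|_*^2}\Big).\tag{5.5}$$

## 6. Conclusion of the proof of Theorem 4.4

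Starting from the sealed array, we remove isolated groups of charges and then pass to blocks of side $R$.

**Removing charges.** Call a plaquette $z$ *inner* if its distance from the top and bottom rows exceeds $Q^6+2$. For inner $z$ put
$$\varphi_z(p)=\min\Big\{1,\Big(6-\frac{\log|p-z|}{\log Q}\Big)^+\Big\},$$
and let $m_z$ be the integer nearest to $\varphi_z\cdot\Gamma/2\pi$. For other $z$ put $m_z=0$.

Call an inner plaquette $z$ *noisy* if $|\varphi_z\cdot d\xi|>1$. We have $\varphi_z\cdot d\xi=f\cdot\xi$, where $f(e)$ is the difference of $\varphi_z$ across $e$. Here
$$\|f\|_2^2\le C/\log Q,\qquad\|f\|_\infty\le CQ^{-5},\qquad\|f\|_*^2\le CQ^{-5}.$$
By (4.4) and (5.5), $z$ is noisy with probability at most $Q^{-400}$, provided $\sigma$ is small.

Call $z$ a *peak* if $m_z\ne0$ and $z$ is the lexicographically first maximizer of $|m|$ among plaquettes within distance $3Q^6$ of $z$. At each peak, subtract $2\pi m_z$ from $\Gamma_z$. The result $\widetilde\Gamma$ is observed, and the charge at each peak has decreased by $m_z$.

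Divide the plaquettes that are now charged into *groups*, by joining any two within distance $3Q^6$. Treat each group of diameter at most $3Q^6$ as follows.

- If its total charge is zero, move all its charges to its first plaquette along shortest dual paths.
- Otherwise, if it comes within $3Q^6$ of the top or bottom row, move its charges vertically out of the slab.

Moving a unit charge across an edge means adding $\pm2\pi$ to $\xi$ on that edge. This preserves (4.2) and affects no observed variable. Denote the new noise by $\tilde\xi$. Each variable of this *cleaned array* depends only on variables of the sealed array within distance $CQ^6$.

For a point $z_0$, let $\mathcal E_1$ be the event that, in the sealed array and within distance $10R$ of $z_0$, no plaquette is noisy and any two charged plaquettes are at most $Q$ apart. Let $\mathcal E_0\subset\mathcal E_1$ be the event that, in addition, there is no charge in this region. By (5.4) and $Q$-dependence,
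$$\mathbf P(\mathcal E_0^c)\le Q^{-170},\qquad\mathbf P(\mathcal E_1^c)\le CR^4Q^{-394}+CR^2Q^{-400}\le Q^{-350}.\tag{6.1}$$

**Lemma 6.1.** *The following hold within distance $7R$ of $z_0$. On $\mathcal E_0$, cleaning changes nothing. On $\mathcal E_1$, the cleaned array has no charge, and $\sum_e|\tilde\xi_e-\xi_e|\le CQ^9$.*

*Proof.* On $\mathcal E_0$ we have $m_z=0$ within distance $9R$, which gives the first assertion.

On $\mathcal E_1\setminus\mathcal E_0$, let $z_1$ be a charged plaquette in the region, and let $t$ be the total charge there. The sum of the absolute charges is at most $CQ^3$, and $\varphi_z$ varies by at most $CQ^{-4}$ over the charged plaquettes. So for inner $z$ within $9R$ of $z_0$,
$$\big|\varphi_z\cdot\Gamma/2\pi-t\varphi_z(z_1)\big|\le\frac1{2\pi}+\frac CQ<\frac12.$$
Thus $m_z$ lies between $0$ and $t$, and it vanishes if $|z-z_1|\ge Q^6$.

If $|z_1-z_0|>8R$, there is nothing to remove within distance $7R$, and nothing changes there. Otherwise there is at most one peak near $z_1$, and the resulting charges form at most one group, of diameter at most $3Q^6$. If $z_1$ is inner, then $m_{z_1}=t$, so this group has total charge zero. If $z_1$ is not inner, the group comes within $3Q^6$ of the top or bottom row. In both cases it is removed, by moving at most $CQ^3$ unit charges a distance at most $CQ^6$. ∎

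**Blocks.** Put $h'=\lfloor h/R\rfloor-2$. To a vertex $\mathsf v=(x,y)$ of $\mathsf S_{h'}$ with $1\le y\le h'$ we associate the block $[Rx,Rx+R)\times(Ry,Ry+R]$. To a bottom (top) leaf we associate the segment with the same columns in row $R$ (row $Rh'+R+1$). Let $\lambda_{\mathsf v}$ be the uniform probability measure on this block or segment.

For an edge $\mathsf e=\mathsf{vv}'$ we define a unit flow $f_{\mathsf e}$ from $\lambda_{\mathsf v}$ to $\lambda_{\mathsf v'}$. It uses the edges parallel to $\mathsf e$ in the union of the two sets. An edge at distance $t$ from their interface carries $(1-t/R)/R$. We have $\sum_{\mathsf e}f_{\mathsf e}(e)\le1/R$ and $\sum_ef_{\mathsf e}(e)\le R$. By the Cauchy–Schwarz inequality,
$$\Big\|\sum_{\mathsf e}F(\mathsf e)f_{\mathsf e}\Big\|_2\le\|F\|_2\quad\text{for all }F.\tag{6.2}$$
The constant 1 in (6.2) is what preserves the stiffness.

Choose a vertex $b_{\mathsf v}$ in the support of $\lambda_{\mathsf v}$, and a unit flow $g_{\mathsf v}$ from $b_{\mathsf v}$ to $\lambda_{\mathsf v}$ inside that support. Using the cleaned array, set
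$$\theta'_{\mathsf v}=\theta_{b_{\mathsf v}}-g_{\mathsf v}\cdot\tilde\xi,\qquad Y'_{\mathsf e}=Y[g_{\mathsf v}+f_{\mathsf e}-g_{\mathsf v'}].$$
In the absence of nearby charges, (4.3) gives
$$Y'_{\mathsf e}-\theta'_{\mathsf v'}+\theta'_{\mathsf v}\equiv f_{\mathsf e}\cdot\tilde\xi.\tag{6.3}$$

Write $[t]_M$ for the point of $[-M,M]$ nearest to $t$. In all cases, let $\xi'_{\mathsf e}$ be the representative of the left side of (6.3) that is nearest to $[f_{\mathsf e}\cdot\tilde\xi]_{N/10}$.

The signed sum of the four flows around a plaquette $\mathsf p$ has no sources, so it equals $\sum_p\psi_{\mathsf p}(p)\partial p$ for some $\psi_{\mathsf p}$. Let $\Gamma'_{\mathsf p}$ be the representative of $dY'(\mathsf p)$ nearest to $[\psi_{\mathsf p}\cdot\widetilde\Gamma]_{N/2}$. This defines an array on $\mathsf S_{h'}$, which we centre at the end.

**Verification of $(c_{k+1})$.** We have $\|f_{\mathsf e}\|_2\le1$, $\|f_{\mathsf e}\|_\infty\le1/R$ and $\|f_{\mathsf e}\|_*^2\le1/R$. By (4.4) and (5.5),
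$$\mathbf P(|f_{\mathsf e}\cdot\xi|>N/20)\le Ce^{-cN}.\tag{6.4}$$
Take $z_0$ to be the common corner of the four blocks around $\mathsf p$. On $\mathcal E_1$, Lemma 6.1 shows that (6.3) holds for the four edges of $\mathsf p$, and that $|f_{\mathsf e}\cdot(\tilde\xi-\xi)|\le CQ^9/R\le1$.

If the events in (6.4) do not occur either, the truncations have no effect. Then $\xi'_{\mathsf e}=f_{\mathsf e}\cdot\tilde\xi$, and $\Gamma'_{\mathsf p}=\psi_{\mathsf p}\cdot\widetilde\Gamma=d\xi'(\mathsf p)$. So $\mathsf p$ is charged with probability at most $Q^{-350}+Ce^{-cN}\le Q_{k+1}^{-200}$.

**Verification of $(b_{k+1})$.** The truncations give $|\xi'|,|\Gamma'|\le N$, even after centring. Before centring, write
$$\xi'_{\mathsf e}=f_{\mathsf e}\cdot\xi^\circ+r_{\mathsf e}.$$
Always $|r_{\mathsf e}|\le Q^{11}$. On $\mathcal E_0$, and outside the event in (6.4), we have $r_{\mathsf e}=f_{\mathsf e}\cdot\xi^*$. By (5.5) and (6.1),
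$$\mathbf Er_{\mathsf e}^2\le CQ^3/R+2Q^{22}Q^{-170}\le Q^{-6}.$$
The $r_{\mathsf e}$ are 10-dependent, as explained under $(a_{k+1})$ below. Together with (6.2), this gives
$$\operatorname{Var}(F\cdot\xi')^{1/2}\le(\sigma_k+CQ^{-3})\|F\|_2\le\sigma_{k+1}\|F\|_2.$$

**Verification of $(d_{k+1})$.** Let $o$ be a leaf of $S$, assigned to the old leaf $v$ and to the new leaf $\mathsf v$. Let $f$ be the cone from $v$ to the segment of $\mathsf v$. Let $f^{\rm out}$ be its restriction to edges at distance more than $Q^7$ from the blocks. Set
$$Z'_o=Z_o+Y[f-g_{\mathsf v}],\qquad\tau'_o=\tau_o+\kappa_o+f^{\rm out}\cdot\xi^\circ,$$
and define $\kappa'_o\in(-\pi,\pi]$ by the identity in $(d_{k+1})$.

On $\mathcal E_0$, taken at $z_0=v$, (4.3) gives $\kappa'_o\equiv(f-f^{\rm out})\cdot\xi^\circ$. Since $\|f-f^{\rm out}\|_2^2\le CQ^7/R$, we get $\mathbf E|\kappa'_o|\le CQ^{-3/2}\le N_{k+1}^{-5}$.

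By $(d_k)$ and (4.5),
$$|\mathbf Ee^{i\tau'_o}|\ge\ell^{-2\eta}(CR)^{-\eta}-N^{-5}\ge(\ell R)^{-2\eta}.$$
The family $(\xi'_{\mathsf e})$ depends only on old variables within distance $CQ^6$ of the blocks. The family $(\tau'_o)$ depends only on old variables at distance more than $Q^7$ from the blocks. The two families are therefore independent.

**Verification of $(a_{k+1})$.** A new variable located at $(x,y)$, including $r_{\mathsf e}$, is a function of old variables and channel noises within distance $3R$ of $(Rx,Ry)$. This gives 10-dependence. A new observed variable uses only observed variables in the same region. It therefore uses only links within horizontal distance $(3R+10)\ell\le10\ell_{k+1}$ of $\ell_{k+1}x$.

This proves Theorem 4.4, and with it Theorem 3.1 and (1.2). ∎

## 7. Extension to $\beta\ge\beta_c$

We return to the original couplings and allow any $\alpha>0$. Constants may now depend on $\beta$. We use two classical inequalities, both valid for arbitrary nonnegative couplings.

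The first is due to Lieb and Rivasseau [Li, Ri]. Let $\Lambda$ be a finite subgraph containing $u$ but not $v$. Let $\partial\Lambda$ be the set of its vertices that are incident to edges outside $\Lambda$. Then
$$G(u,v)\le\sum_{z\in\partial\Lambda}G_\Lambda(u,z)\,G(z,v).\tag{7.1}$$

The second is due to McBryan and Spencer [MS]. For every real function $g$,
$$G_\Lambda(u,v)\le\exp\Big(g(v)-g(u)+\sum_{e=zz'\in\Lambda}\beta_e\big(\cosh(g(z)-g(z'))-1\big)\Big).$$
Suppose that $\Lambda$ has at most $h$ rows. Let $g$ depend only on the abscissa, with a small slope of order $1/h$ between $u$ and $v$, and constant elsewhere. This gives
$$G_\Lambda(u,v)\le e^{-c|u_1-v_1|/h}.\tag{7.2}$$
In the half-plane, take
$$g(z)=\frac1{\pi\beta}\Big(\log^+\frac{x/2}{1+\|z\|_2}-\log^+\frac{x/2}{1+\|z-(x,0)\|_2}\Big).$$
The sum over edges is at most $(\pi\beta)^{-1}\log x+C$. Hence
$$G^+(x)\le Cx^{-1/(\pi\beta)}\qquad(x\ge1).\tag{7.3}$$

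Call a row a *$(\delta,N)$-barrier* if $G(z,v)\le\delta$ whenever $z$ is in that row and $|z-v|\ge N$. Suppose there are such barriers $y_-\in[-N,-1]$ and $y_+\in[1,N]$. Apply (7.1) to $[-N^2,N^2]\times[y_-,y_+]$, and use (7.2) on the vertical sides. We obtain
$$G(0,v)\le CN^2(\delta+e^{-cN})\qquad\text{for }|v|\ge2N^2.\tag{7.4}$$

**Lemma 7.1.** *Let $\Psi_n=\sum_{|z|=n}G_{[-n,n]^2}(0,z)$. Then $\beta$ is fast if and only if $n\,\mathbb E\Psi_n<2^{-33}$ for some $n\ge1$. In particular, no finite $\beta\ge\beta_c$ is fast.*

*Proof.* The condition is clearly necessary. Conversely, suppose that $n\,\mathbb E\Psi_n<\delta\le2^{-33}$.

With probability at least $1/2$, the translates of $\Psi_n$ to $n$ given consecutive rows are all at most $2\delta$. This event is decreasing in the environment. By Harris' inequality, the same bound holds on $(2M+1)n$ consecutive rows with probability at least $2^{-2M-1}$. In that case, $M$ iterations of (7.1) show that a central row is a $((2\delta)^M,Mn+1)$-barrier.

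Take $M=\lfloor\frac14\log_2N\rfloor$. On each side of row $0$, and within distance $N$ of it, there are at least $cN/(n\log N)$ independent trials. So for large $N$, both barriers needed for (7.4) exist with probability at least $1-e^{-N^{1/3}}$. Consequently
$$\mathbb E\,G(0,v)=O\big(|v|^{1-\frac18\log_2(1/2\delta)}\big).$$
The exponent is at most $-3$, so $n\,\mathbb E\Psi_n\to0$. The argument can then be repeated with arbitrarily small $\delta$. Thus $\beta$ is fast.

Finally, $\mathbb E\Psi_n$ is continuous in $\beta$, so the set of fast values is open. ∎

**Lemma 7.2.** *Suppose that for some $0<\delta<1/\alpha$,*
$$\limsup_{n\to\infty}\mathbb P\Big(\sum_{|x|\le n}G^+(x)\le n^{1/\alpha-\delta}\Big)>0.\tag{7.5}$$
*Then $\beta$ is fast.*

*Proof.* Let $n\to\infty$ along a sequence on which the probability in (7.5) is at least some $p>0$. Call a layer *weak* if $J_y\le n^{-1/\alpha+\delta/2}$. By (1.1), this has probability $n^{-1+\alpha\delta/2+o(1)}$. Deleting the weak layers cuts the plane into strips. Beyond the first weak layer on either side of row $0$, these strips are i.i.d., and their law is invariant under vertical reflection.

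In the XY model on one strip alone, let $\chi_-$ be the sum of the correlations between a vertex of the bottom row and all vertices of that row. Define $\chi_+$ in the same way for the top row. Call the strip *good* if it has at most $n^{1-\alpha\delta/4}$ rows and $\chi_\pm\le2n^{1/\alpha-\delta}$.

The height condition fails with probability at most $e^{-n^c}$. When it holds, (7.2) shows that columns at distance more than $n$ contribute $o(1)$ to $\chi_-$. The other terms are bounded by those of the half-plane above the bottom row, whose environment has the original law. So the height condition and the bound on $\chi_-$ hold together with probability at least $p/2$.

Given the height, the couplings inside the strip are i.i.d. The bounds on $\chi_-$ and on $\chi_+$ are then decreasing events of equal probability. By the inequalities of Harris and Jensen, a strip is good with probability at least $p^2/4$.

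The two-point function of a strip is a positive semidefinite kernel, invariant under horizontal translations. The sum of the correlations between a bottom vertex and the whole top row is therefore at most $\sqrt{\chi_-\chi_+}$.

Let $z$ be in the top or bottom row of a good strip, and let $|z-v|>2n$. Apply (7.1) to the part of the strip within $n$ columns of $z$, together with the weak edges attached to it. A pendant weak edge contributes a factor at most $\beta n^{-1/\alpha+\delta/2}$, and the vertical sides are controlled by (7.2). Thus
$$G(z,v)\le4\beta n^{-\delta/2}\max_{z'}G(z',v)+e^{-n^c},$$
where $z'$ ranges over vertices within distance $2n$ of $z$ in the facing rows of the two adjacent strips.

Fix an integer $M>42/\delta$. If $2M+1$ consecutive strips are good, $M$ iterations show that the bottom row of the middle one is an $(n^{-20},n^2)$-barrier.

Examine the first $\lfloor\sqrt n\rfloor$ disjoint groups of $2M+1$ strips on each side of row $0$. With probability at least $1-e^{-n^c}$, they all lie within distance $n^2$, and on each side one group consists of good strips. Now (7.4), with $N=n^2$, gives $\mathbb E\,G(0,v)\le Cn^{-16}$ for $|v|=r:=2n^4$. Hence $r\,\mathbb E\Psi_r\le Cn^{-8}$, and Lemma 7.1 applies. ∎

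*End of the proof of Theorem 1.1.* Let $\beta\ge\beta_c$ be finite. By Lemmas 7.1 and 7.2, condition (7.5) fails for every $\delta\in(0,1/\alpha)$. Since $1/\alpha=1-\zeta$, this proves (1.3).

On the other hand, (7.3) bounds the sum in (7.5) by $n^{(1-1/(\pi\beta))^++o(1)}$. Therefore $1/\alpha\le1-1/(\pi\beta)$, which forces $\alpha>1$ and $\pi\beta\ge1/\zeta$. This gives (a) and the lower bound on $\beta_c$ in (b). The rest of (b) was proved in Sections 2–6. ∎
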